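\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\emptyset}{\varnothing}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Pf}{\operatorname{Pf}}

\begin{document}

\title{Every Class of Graph States Is Universal\\ or Classically Simulable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The isotropic system of a graph $G$ determines a vector $\psi_G$, the graph state of $G$. We prove that every class of graphs has at least one of the following two properties. Either every quantum state can be obtained with positive probability by single-qubit measurements on some member of the class, or every adaptive sequence of single-qubit measurements on a member of the class can be simulated in randomized polynomial time. This is the statement of Geelen's simulation conjecture, with arbitrary measurements in place of the Pauli measurements that define vertex-minors. The algorithm needs no decomposition of the input graph. It finds a recurrence, of the kind that Pfaffians provide for circle graphs, and we show that such a recurrence exists in every class that is not universal. We also prove that the dimension of the set of obtainable $s$-qubit states is either $2^s$ for every $s$ or bounded by a polynomial in $s$.
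\end{abstract}

\section{Introduction}

All graphs considered here are finite and simple. The adjacency matrix $A(G)$ of a graph $G$ has entries in $GF(2)$. If $X,Y\subseteq V(G)$ are disjoint, then $e(X)$ is the number of edges with both ends in $X$, and $e(X,Y)$ is the number of edges between $X$ and $Y$. The symmetric difference of sets is written $X+Y$. For a vector $w$ indexed by vertices, $w^X=\prod_{v\in X}w_v$. The space $\C^{2^S}$ has one coordinate for each subset of $S$; equivalently, it is a tensor product of copies of $\C^2$, called \emph{qubits}, one for each element of $S$. We use only elementary facts about dimensions of complex algebraic varieties.

A \emph{circle graph} is the intersection graph of a family of chords of a circle. Brijder and Traldi~\cite{BT} showed that circle graphs are distinguished from all other graphs by an algebraic property: they are the graphs whose isotropic 3-matroids are representable over every field. The isotropic system~\cite{Bo} that underlies this 3-matroid also has a standard realization over $\C$. It is the stabilizer group, up to signs, of the following vector~\cite{VDD}.

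\begin{definition}
The \emph{graph state} of $G$ is the vector $\psi_G\in\C^{2^{V(G)}}$ whose $X$ coordinate is $(-1)^{e(X)}$. Its generating polynomial is
\[
F_G(w)=\sum_{X\subseteq V(G)}(-1)^{e(X)}w^X .
\]
\end{definition}

Circle graphs are exceptional in this setting too. Single-qubit measurements on graph states suffice for all of quantum computation~\cite{RB}. For a circle graph, however, $F_G$ is a Pfaffian, and the measurements can be simulated efficiently on a classical computer~\cite{BR,HIPTZ,HMPC}. Efficient simulation is also known for graphs of bounded rank-width, by a different method~\cite{VDVB}. Geelen's \emph{simulation conjecture} (see~\cite{M,HMPC}) asserts that it is possible in every class of graphs that excludes some graph as a vertex-minor.

Vertex-minors describe the states that are left after some of the qubits of $\psi_G$ are measured in Pauli bases~\cite{VDD}. We allow arbitrary bases.

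\begin{definition}
\label{produce}
Let $S\subseteq V(G)$, and choose a nonzero pair $(\alpha_v,\beta_v)\in\C^2$ for each $v\notin S$. The resulting \emph{contraction} of $\psi_G$ is the vector in $\C^{2^S}$ whose $X$ coordinate is
\[
\sum_{Y\subseteq V(G)\setminus S}(-1)^{e(X\cup Y)}\,\beta^Y\alpha^{V(G)\setminus(S\cup Y)} .
\]
We say that $G$ \emph{produces} a nonzero vector $\psi\in\C^{2^s}$ if $\psi$ is a scalar multiple of a contraction of $\psi_G$, for some identification of $S$ with $\{1,\dots,s\}$. A class of graphs is \emph{universal} if for every $s$, each nonzero vector of $\C^{2^s}$ is produced by some member of the class.
\end{definition}

In physical terms, $G$ produces $\psi$ if measuring the qubits outside $S$ can leave the state $\psi$ with positive probability. This is a probabilistic form of the universality studied by Van den Nest, D\"ur, Miyake and Briegel~\cite{VDMB}.

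\begin{definition}
\label{free}
For $S\subseteq V(G)$, let $T_{G,S}:\C^{V(G)\setminus S}\to\C^{2^S}$ be given by
\[
T_{G,S}(w)_X=\sum_{Y\subseteq V(G)\setminus S}(-1)^{e(X\cup Y)}w^Y .
\]
The set $S$ is \emph{free} in $G$ if the image of $T_{G,S}$ is Zariski dense.
\end{definition}

A \emph{measurement scheme} is a polynomial-time rule which, given the outcomes obtained so far, selects an unmeasured qubit and an orthogonal basis of $\C^2$ in which to measure it. We take the basis vectors to have entries in $\Q(i)$. Here is our main result.

\begin{theorem}
\label{main}
For every class $\cC$ of graphs, the following four conditions are equivalent.
\begin{enumerate}
\item $\cC$ is not universal.
\item There is a graph $H$ such that no member of $\cC$ produces $\psi_H$.
\item There is an integer $d\geq1$ such that no member of $\cC$ has a free set of $d$ vertices.
\item The Zariski closure of the set of vectors in $\C^{2^s}$ produced by members of $\cC$ has dimension bounded by a polynomial in $s$.
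\end{enumerate}
If they hold, then there are randomized algorithms for the following tasks, with running time polynomial in the size of the input and $\log(1/\varepsilon)$.
\begin{enumerate}
\item[(a)] Given $G\in\cC$ and $w\in\Q(i)^{V(G)}$, compute $F_G(w)$ exactly, with error probability at most $\varepsilon$.
\item[(b)] Given $G\in\cC$ and a measurement scheme, sample the outcomes of the scheme on $\psi_G$, to within total variation distance $\varepsilon$.
\end{enumerate}
\end{theorem}

Thus a family of graph states cannot give a superpolynomial quantum speedup through single-qubit measurements unless it is able to produce every state. If $\cC$ is closed under passing from $G$ to the graphs whose states $G$ produces, then either $\cC$ contains all graphs or $\cC$ can be simulated. Without such a closure assumption a class may be both universal and simulable, as one sees by adding many isolated vertices to every graph.

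Part (a) is a consequence of the following statement about arbitrary graphs.

\begin{theorem}
\label{algorithm}
For each $d\geq1$ there is a randomized algorithm that takes any graph $G$, any $w\in\Q(i)^{V(G)}$ and any $\varepsilon>0$, and with probability at least $1-\varepsilon$ returns either $F_G(w)$ or a free set of $d$ vertices of $G$. Its running time is polynomial in the size of the input and $\log(1/\varepsilon)$.
\end{theorem}

We do not prove Geelen's conjecture in its original form. A class that is not universal excludes a vertex-minor, but we have not proved the converse. Theorem~\ref{main} reduces the conjecture to that converse, which makes no mention of algorithms or running times. We verify that the classes of bounded rank-width and the bounded perturbations of circle graphs are not universal. The polynomial-time simulations for bounded rank-width and for circle graphs are therefore instances of a single one, although our exponents are far larger than those of the specialized algorithms.

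Three ideas are borrowed. Computing a large quantity from a table of smaller ones by a rational recurrence is the pattern of Dodgson's condensation of determinants. Differentiating an equation of least degree, to obtain one that is linear in a new coordinate, is a device used by Draisma and Kuttler~\cite{DK} and by Draisma and Eggermont~\cite{DE} in proving finiteness theorems for varieties of tensors. The step from (a) to (b) is the sampling method of Bravyi, Gosset and Liu~\cite{BGL}. What makes the recurrence work here is a translation symmetry of graph states. It lets us solve an equation for whichever coordinate we need, and it lets the algorithm find the equation from values it already knows.

The paper is organized as follows. Section~\ref{sec:free} contains three lemmas about free sets, and Section~\ref{sec:rec} derives the recurrence. In Section~\ref{sec:equiv} we prove that the four conditions of Theorem~\ref{main} are equivalent. Theorem~\ref{algorithm} is proved in Section~\ref{sec:alg}, and the proof of Theorem~\ref{main} is finished in Section~\ref{sec:complete}. Section~\ref{sec:example} illustrates the recurrence. In Section~\ref{sec:circle} we return to circle graphs and vertex-minors, and in Section~\ref{sec:matroid} we give a consequence for binary matroids.

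\section{Free sets}
\label{sec:free}

We first show that a large free set accounts for every small state.

\begin{lemma}
\label{everything}
If $G$ has a free set of $s+2^s$ vertices, then $G$ produces every nonzero vector in $\C^{2^s}$.
\end{lemma}

\begin{proof}
Write the free set as $S=S_0\cup S_1$, with $|S_0|=s$ and $|S_1|=2^s$, and let $\psi\in\C^{2^{S_0}}$ be nonzero. For $\xi\in\C^{2^S}$, define $c_\xi:\C^{S_1}\to\C^{2^{S_0}}$ by
\[
c_\xi(t)_X=\sum_{Y\subseteq S_1}\xi_{X\cup Y}\,t^Y .
\]
Identify the elements of $S_1$ with the subsets of $S_0$. There is then a vector $\xi_0$ with $c_{\xi_0}(t)=\psi+t$. By the implicit function theorem, the equation $c_\xi(t)=\psi$ has a solution for every $\xi$ in some Euclidean neighborhood of $\xi_0$.

The image of $T_{G,S}$ is constructible and Zariski dense, so it contains a nonempty Zariski open set. It therefore meets this neighborhood, say in $\xi=T_{G,S}(w)$. If $c_\xi(t)=\psi$, then $T_{G,S_0}(w,t)=\psi$.
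\end{proof}

\begin{lemma}
\label{Hs}
For each $s$ there is a graph $H_s$ with a free set of $s$ vertices.
\end{lemma}

\begin{proof}
Begin with a stable set $S$ of $s$ vertices. For each $B\subseteq S$ add a vertex whose neighborhood is $B$. Then
\[
T_{H_s,S}(w)_X=\prod_{B\subseteq S}\bigl(1+(-1)^{|B\cap X|}w_B\bigr).
\]
The Jacobian matrix at $w=0$ has entries $(-1)^{|B\cap X|}$, so it is nonsingular.
\end{proof}

By definition, a set that is not free gives rise to a polynomial equation. It is important that the degree of this equation can be bounded independently of $G$.

\begin{lemma}
\label{degree}
Suppose $S$ is not free in $G$, and $|S|=d$. Then there is a nonzero polynomial $f$, with rational coefficients and of degree at most $(2^d)!$, such that $f\circ T_{G,S}=0$.
\end{lemma}

\begin{proof}
Let $N=2^d$ and $\Delta=N!$. The closure of the image of $T_{G,S}$ is an irreducible variety of some dimension $r<N$, and $r$ is the generic rank of the Jacobian matrix. Choose a rational point at which $r$ columns of this matrix are independent, and fix all the other variables at their values at that point. We obtain a map $T':\C^r\to\C^N$ whose image has dimension $r$. By irreducibility, the images of $T'$ and $T_{G,S}$ have the same closure.

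Each coordinate of $T'$ has degree at most $1$ in each variable. Hence $f\mapsto f\circ T'$ maps the rational polynomials of degree at most $\Delta$ linearly into a space of dimension $(\Delta+1)^r$. The domain has dimension
\[
\binom{\Delta+N}{N}\geq\frac{(\Delta+1)^N}{N!}>(\Delta+1)^{N-1}\geq(\Delta+1)^r,
\]
so this map has a nonzero kernel.
\end{proof}

\section{A recurrence}
\label{sec:rec}

Fix $d\geq1$, and let
\[
\Delta=(2^d)!\qquad\text{and}\qquad D=d+\Delta .
\]
Let $G$ be a graph and $C\subseteq V(G)$. For each $X\subseteq V(G)\setminus C$ we define a polynomial in the variables $w_c$, $c\in C$:
\[
g_X(w)=\sum_{Y\subseteq C}(-1)^{e(Y)+e(X,Y)}w^Y .
\]
Let $\sigma_X:\C^C\to\C^C$ change the sign of $w_c$ for each $c$ that has an odd number of neighbors in $X$. Then $g_X=g_\emptyset\circ\sigma_X$ and $\sigma_{X+X'}=\sigma_X\circ\sigma_{X'}$, so
\begin{equation}
\label{translate}
g_{X+X'}=g_X\circ\sigma_{X'}\qquad\text{for all }X,X'\subseteq V(G)\setminus C .
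\end{equation}
Consequently any polynomial identity among the $g_X$ remains valid when the same set is added to all the subscripts.

\begin{definition}
Let $U\subseteq V(G)\setminus C$ have $D$ elements. A \emph{$U$-relation} is a pair $(p,q)$ of rational polynomials of degree at most $\Delta$, in variables $y_B$ indexed by the nonempty subsets $B$ of $U$, such that
\begin{equation}
\label{relation}
p\bigl((g_B)_B\bigr)\,g_\emptyset+q\bigl((g_B)_B\bigr)=0
\end{equation}
identically in $w$. It is \emph{effective} if $p\bigl((g_B)_B\bigr)$ is not the zero polynomial.
\end{definition}

If $(p,q)$ is a $U$-relation and $U\subseteq X\subseteq V(G)\setminus C$, then composing \eqref{relation} with $\sigma_X$ gives
\begin{equation}
\label{recurrence}
p\bigl((g_{X\setminus B})_B\bigr)\,g_X+q\bigl((g_{X\setminus B})_B\bigr)=0 .
\end{equation}
If the relation is effective then the coefficient of $g_X$ is a nonzero polynomial, because $\sigma_X$ is invertible. So \eqref{recurrence} expresses $g_X$ in terms of polynomials indexed by proper subsets of $X$.

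\begin{proposition}
\label{effective}
Let $U\subseteq V(G)\setminus C$ have $D$ elements. If some $d$-element subset of $U$ is not free in $G$, then there is an effective $U$-relation.
\end{proposition}

\begin{proof}
Let $S\subseteq U$ be such a subset. Write $U\setminus S=\{j_1,\dots,j_\Delta\}$ and $J_k=\{j_1,\dots,j_k\}$. For $0\leq k\leq\Delta$, let $T^k$ be the map obtained from $T_{G,S}$ by setting the variables outside $C\cup J_k$ equal to $0$. If we denote the variables indexed by $J_k$ by $t$, then
\[
T^k(w,t)_X=\sum_{Y\subseteq J_k}(-1)^{e(X\cup Y)}\,t^Y g_{X\cup Y}(w)\qquad\text{for }X\subseteq S .
\]
Let $m_k$ be the least degree of a nonzero rational polynomial that vanishes on the image of $T^k$. These images are nested, so Lemma~\ref{degree} gives
\[
1\leq m_0\leq m_1\leq\dots\leq m_\Delta\leq\Delta .
\]
Hence $m_k=m_{k+1}$ for some $k<\Delta$. Put $j=j_{k+1}$, and choose a rational polynomial $f$ of degree $m_{k+1}$ with $f\circ T^{k+1}=0$.

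As $f$ is not constant, it has a nonzero partial derivative $\partial_{X_0}f$, where $X_0\subseteq S$. This derivative has degree less than $m_k$, so it does not vanish on the image of $T^k$. We may therefore choose $\tau\in\Q^{J_k}$ such that
\begin{equation}
\label{nonzero}
(\partial_{X_0}f)\bigl(T^k(w,\tau)\bigr)\text{ is a nonzero polynomial in }w.
\end{equation}

Differentiate the identity $f\circ T^{k+1}=0$ with respect to $t_j$. Then set $t_j=0$, and give the other $t$ variables the values $\tau$. The result is
\begin{equation}
\label{linear}
\sum_{X\subseteq S}\ \sum_{Y\subseteq J_k}(-1)^{e(X\cup Y\cup\{j\})}\,\tau^Y\,(\partial_Xf)\bigl(T^k(w,\tau)\bigr)\;g_{X\cup Y\cup\{j\}}(w)=0 .
\end{equation}
The coordinates of $T^k(w,\tau)$ are rational linear combinations of polynomials $g_B$ with $B\subseteq U$ and $j\notin B$. So \eqref{linear} is an identity of degree at most $\Delta$ among the $g_B$ with $B\subseteq U$. Each $g_B$ with $j\in B$ occurs in at most one of its terms, and occurs linearly there. By \eqref{nonzero}, the coefficient of $g_{B_0}$ is a nonzero polynomial in $w$, where $B_0=X_0\cup\{j\}$.

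Now compose \eqref{linear} with $\sigma_{B_0}$. By \eqref{translate} this replaces $g_{B_0}$ with $g_\emptyset$, and it replaces every other $g_B$ with $g_{B+B_0}$, where $B+B_0$ is a nonempty subset of $U$. The resulting identity is an effective $U$-relation.
\end{proof}

\section{The equivalence of the four conditions}
\label{sec:equiv}

The implication $2\Rightarrow1$ of Theorem~\ref{main} is immediate, and $1\Rightarrow3$ follows from Lemma~\ref{everything}.

To prove $4\Rightarrow2$, suppose that every graph state is produced by some member of $\cC$. A graph that produces $\psi_{H_s}$ also produces every vector that $H_s$ produces. By Lemma~\ref{Hs}, the closure mentioned in condition 4 is then all of $\C^{2^s}$, for every $s$. So condition 4 fails.

The remaining implication, $3\Rightarrow4$, is the next proposition.

\begin{proposition}
\label{growth}
Suppose no member of $\cC$ has a free set of $d$ vertices. Then the vectors in $\C^{2^s}$ produced by members of $\cC$ lie in an algebraic set of dimension $O(s^D)$.
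\end{proposition}

\begin{proof}
Let $S=\{1,\dots,s\}$. For $X\subseteq S$ with $|X|\geq D$, let $U(X)$ consist of the first $D$ elements of $X$. Consider the following parameters: a number $\gamma_X$ for each $X\subseteq S$ with $|X|<D$, and the coefficients of a pair $(p_U,q_U)$ of polynomials of degree at most $\Delta$ for each $D$-element set $U\subseteq S$. There are $O(s^D)$ parameters. Define $\gamma_X$ for $|X|\geq D$ recursively, by
\[
\gamma_X=-\frac{q_{U(X)}\bigl((\gamma_{X\setminus B})_B\bigr)}{p_{U(X)}\bigl((\gamma_{X\setminus B})_B\bigr)} ,
\]
where $B$ ranges over the nonempty subsets of $U(X)$. On the open set of parameter values for which no denominator vanishes, this defines a regular map into $\C^{2^S}$. Let $\Gamma$ be the closure of the set of scalar multiples of points of its image. Then $\Gamma$ has dimension $O(s^D)$, and it is defined without reference to any graph.

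Now let $G\in\cC$ and $S\subseteq V(G)$, and take $C=V(G)\setminus S$. Proposition~\ref{effective} provides an effective $U$-relation for each $D$-element set $U\subseteq S$. By \eqref{recurrence}, the vector $(g_X(w))_{X\subseteq S}$ lies in $\Gamma$ for generic $w$, and hence for all $w$. Since $T_{G,S}(w)_X=(-1)^{e(X)}g_X(w)$, the image of $T_{G,S}$ lies in one of the finitely many sets obtained from $\Gamma$ by changing the signs of some coordinates. The same set contains every contraction of $\psi_G$ to $S$, because such a contraction is a limit of scalar multiples of vectors $T_{G,S}(w)$.
\end{proof}

\section{The algorithm}
\label{sec:alg}

In this section we prove Theorem~\ref{algorithm}. The constants implied by $O(\cdot)$ depend only on $d$.

Order the vertices of $G$ arbitrarily as $v_1,\dots,v_n$. Let $g^k_X$ be the polynomial $g_X$ of Section~\ref{sec:rec} for the set $C_k=\{v_1,\dots,v_k\}$, and regard it as a function on $\C^{V(G)}$. Then $g^0_X=1$ and $g^n_\emptyset=F_G$. If $v=v_{k+1}$ and $X\subseteq V(G)\setminus C_{k+1}$, then separating the subsets of $C_{k+1}$ that contain $v$ from those that do not gives
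\begin{equation}
\label{step}
g^{k+1}_X(z)=g^k_X(z)+(-1)^{e(X,\{v\})}\,z_v\,g^k_{X\cup\{v\}}(z).
\end{equation}
Used alone, \eqref{step} calls for subscripts of unbounded size. We use \eqref{recurrence} to keep their size at most $D$.

Two difficulties have to be met. The relations are not known in advance, and the coefficient in \eqref{recurrence} might vanish at the given point $w$. We deal with both by working at several random points simultaneously.

Let $M$ be the dimension of the space of all pairs $(p,q)$ of polynomials of degree at most $\Delta$ in $2^D-1$ variables. It depends only on $d$. Let $L$ be a power of $2$, to be specified below. Choose $z^1,\dots,z^M$ and $r$ independently and uniformly from $\{1,\dots,L\}^{V(G)}$, and put
\[
\Pi=\{z^1,\dots,z^M\}\cup\{w+sr\mid s=1,\dots,n+1\}.
\]
We call $z^1,\dots,z^M$ the \emph{test points}.

The $k$th \emph{table} lists the values $g^k_X(z)$, for all $z\in\Pi$ and all $X\subseteq V(G)\setminus C_k$ with $|X|\leq D$. Every entry of the $0$th table is $1$. Given the $k$th table, the algorithm performs the following steps for each $X\subseteq V(G)\setminus C_k$ with $|X|=D+1$.
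\begin{enumerate}
\item Let $U$ consist of the first $D$ elements of $X$. Find a basis of the space of pairs $(p,q)$ that satisfy \eqref{relation} at all the test points. This is a linear system of constant size, and its coefficients are determined by the table because $|U|=D$.
\item For each $z\in\Pi$, look for a member $(p,q)$ of this basis with
\[
p\bigl((g^k_{X\setminus B}(z))_B\bigr)\neq0 .
\]
If there is one, use it to calculate $g^k_X(z)$ from \eqref{recurrence}. If there is none, stop and return any $d$-element subset of $U$.
\end{enumerate}
The $(k+1)$st table is then calculated from \eqref{step}. The $n$th table contains the values $F_G(w+sr)$ for $s=1,\dots,n+1$. As $F_G(w+sr)$ is a polynomial in $s$ of degree at most $n$, the algorithm finds $F_G(w)$ by interpolation.

To analyze the algorithm, fix an effective $U$-relation for every $k$ and $U$ for which one exists. Call the random choices \emph{good} if the following hold, for every $k$ and $X$ and the corresponding set $U$.
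\begin{enumerate}
\item[I.] Every pair that satisfies \eqref{relation} at all the test points is a $U$-relation.
\item[II.] If an effective $U$-relation has been fixed, then the coefficient of $g^k_X$ in the corresponding identity \eqref{recurrence} is nonzero at every point of $\Pi$.
\end{enumerate}

\begin{lemma}
If the random choices are good, then the output is correct.
\end{lemma}

\begin{proof}
By property I, every pair used in step 2 is a $U$-relation. By induction on $k$, all the calculated values are correct.

Suppose the algorithm stops in step 2. Then the coefficient of $g^k_X$ vanishes at $z$ for every member of the basis, and hence for every $U$-relation. By property II there is no effective $U$-relation. Proposition~\ref{effective} now implies that every $d$-element subset of $U$ is free.
\end{proof}

\begin{lemma}
The probability that the random choices are not good is $O(n^{D+4}/L)$.
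\end{lemma}

\begin{proof}
We use the Schwartz--Zippel lemma~\cite{Sch}: a nonzero polynomial of degree $m$ vanishes with probability at most $m/L$ at a uniformly random point of a product of $L$-element sets.

Fix $k$ and $U$. As $(p,q)$ ranges over all pairs, the left side of \eqref{relation} ranges over a space of polynomials of degree at most $(\Delta+1)n$. Let $h_1,\dots,h_m$ be a basis of this space, so $m\leq M$. Since the $h_a$ are linearly independent, $\det\bigl(h_a(z^b)\bigr)_{a,b\leq m}$ is a nonzero polynomial in the coordinates of the test points. Its degree is at most $M(\Delta+1)n$. If it does not vanish, then property I holds for $k$ and $U$. There are at most $n^{D+1}$ choices of $k$ and $U$.

The coefficient mentioned in property II is a nonzero polynomial of degree at most $\Delta n$. Each point of $\Pi$ is uniformly distributed over a product of $L$-element sets, and there are $O(n^{D+3})$ choices of $k$, $X$ and the point. A union bound completes the proof.
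\end{proof}

We may therefore take $L=O(n^{D+4}/\varepsilon)$. The algorithm performs $O(n^{D+3})$ arithmetic operations. When the choices are good, each table entry is the value at a point of $\Pi$ of a multi-affine polynomial with coefficients $\pm1$. Its bit length is then bounded by a polynomial in the size of the input and $\log L$. The same is true of the numbers in steps 1 and 2, since each is obtained from table entries by a bounded number of operations. If a table entry ever exceeds this bound, the choices were not good and we abandon the calculation. This proves Theorem~\ref{algorithm}.

\section{Completing the proof of Theorem~\ref{main}}
\label{sec:complete}

Suppose $\cC$ satisfies condition 3. Then part (a) of Theorem~\ref{main} follows directly from Theorem~\ref{algorithm}.

An \emph{amplitude} of $G$ is a contraction of $\psi_G$ with $S=\emptyset$. Every amplitude with $\alpha_v,\beta_v\in\Q(i)$ can be found from one evaluation of $F_G$. Indeed, let $X=\{v\mid\alpha_v=0\}$. Put $w_v=0$ for $v\in X$, and $w_v=(-1)^{e(X,\{v\})}\beta_v/\alpha_v$ for $v\notin X$. The amplitude is then
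\[
(-1)^{e(X)}\,\beta^X\,\alpha^{V(G)\setminus X}\,F_G(w).
\]

For completeness, we include the argument of~\cite{BGL} that derives part (b) from the ability to compute amplitudes. Let $\mu_k$ be the joint distribution of outcomes when we carry out the first $k$ measurements of the scheme, and then measure all the remaining qubits in the standard basis. All coordinates of $\psi_G$ have the same modulus, so $\mu_0$ is uniform.

Suppose we have a sample from $\mu_k$. Its first $k$ outcomes determine the next qubit $v$ and the next basis $\{u_0,u_1\}$. The basis in which $v$ is measured has no effect on the joint distribution of the outcomes at the other qubits. Hence we obtain a sample from $\mu_{k+1}$ by keeping those outcomes and drawing a new outcome at $v$ from its conditional distribution under $\mu_{k+1}$. The conditional probability of $u_b$ is proportional to $|a_b|^2/\|u_b\|^2$. Here $a_b$ is the amplitude whose pair $(\alpha,\beta)$ at each vertex is the complex conjugate of the basis vector observed there, with $u_b$ at $v$.

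The entire scheme is thus simulated with $2n$ amplitude calculations and $n$ random choices with rational probabilities. Allowing each of these an error probability of $\varepsilon/(3n)$ gives part (b). The proof of Theorem~\ref{main} is complete.

\section{An example}
\label{sec:example}

Small identities illustrate how the recurrence is used. Suppose $G[C]$ has two components, the vertex $a\notin C$ has no neighbor in the second, and the vertex $b\notin C$ has no neighbor in the first. Then $g_\emptyset\,g_{\{a,b\}}=g_{\{a\}}\,g_{\{b\}}$. This identity involves only sets with at most two elements, so it can be detected from a table of their values. Its translate
\[
g_X=\frac{g_{X\setminus\{a\}}\;g_{X\setminus\{b\}}}{g_{X\setminus\{a,b\}}}
\]
holds for every $X$ that contains $a$ and $b$, however large $X$ may be.

More generally, suppose $G$ has rank-width at most $1$. Any four vertices outside $C$ are separated into two pairs $P$ and $P'$ by a cut of rank at most $1$. By the proof of Lemma~\ref{linked} below, the $4\times4$ matrix with entries
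\[
(-1)^{e(X\cup X')}g_{X\cup X'},\qquad X\subseteq P,\quad X'\subseteq P',
\]
has rank at most $2$ over the field of rational functions. Take a largest nonsingular square submatrix, and add one more row and column. The determinant of the enlarged matrix is zero. This equation is linear in the new corner entry, with a nonzero coefficient, and a translation moves that entry to $g_\emptyset$. Proposition~\ref{effective} says that a relation of the same kind is available when the underlying equations are not determinantal, and when we do not know what they are.

\section{Circle graphs and vertex-minors}
\label{sec:circle}

In this section we give a structural condition which implies that a class is not universal. Let $\dim(G,S)$ be the dimension of the closure of the cone
\[
\{\lambda\,T_{G,S}(w)\mid\lambda\in\C,\ w\in\C^{V(G)\setminus S}\}.
\]
If $S$ is free then $\dim(G,S)=2^{|S|}$.

For $X\subseteq V(G)$, let $R_X$ be the row space of the submatrix $A(G)[X,V(G)\setminus X]$. Its dimension $\rho(X)$ is the \emph{cut-rank} of $X$. For $Y\subseteq X$, let $r(Y)\in R_X$ be the sum of the rows indexed by $Y$. A set $S$ is \emph{well-linked} if $\rho(X)\geq\min\{|S\cap X|,|S\setminus X|\}$ for every $X$.

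\begin{lemma}
\label{linked}
Every free set is well-linked.
\end{lemma}

\begin{proof}
Let $X\subseteq V(G)$. Arrange the coordinates of $T_{G,S}(w)$ in a matrix, with rows indexed by the subsets of $S\cap X$ and columns by the subsets of $S\setminus X$. If $Y\subseteq X$ and $Y'\cap X=\emptyset$, then the parity of $e(Y,Y')$ depends only on $r(Y)$ and $Y'$. Grouping the terms of $T_{G,S}$ according to $r(Y)$ expresses the matrix as a sum of $2^{\rho(X)}$ matrices of rank at most $1$. If $S$ is free then the matrix has full rank for some $w$, and the inequality follows.
\end{proof}

The Pfaffian formula in the next proof is a form of the free-fermion description used in~\cite{BR,HIPTZ}.

\begin{lemma}
\label{circle}
If $G$ is a circle graph and $|S|=s$, then $\dim(G,S)\leq1+s(2s-1)$.
\end{lemma}

\begin{proof}
Number the ends of the chords $1,\dots,2n$ around the circle, and let $[X]$ be the set of ends of the chords in $X$. Let $K$ be the skew-symmetric $2n\times2n$ matrix with every entry above the diagonal equal to $1$. Every principal submatrix of $K$ of even order has Pfaffian $1$. Let $W$ be the skew-symmetric matrix whose $(a,b)$ entry is $(-1)^{a+b-1}w_v$ when $a<b$ are the ends of the chord $v$, and whose other entries above the diagonal are $0$.

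We use the expansion
\[
\Pf(W+K)=\sum_{I}(-1)^{\sum_{a\in I}a-|I|/2}\,\Pf W[I]\,\Pf K[I^c],
\]
where $I$ ranges over sets of even size~\cite{St}. Only the sets $I=[X]$ contribute. The sign of a perfect matching in a Pfaffian is the parity of its number of crossings, so the term for $[X]$ is $(-1)^{e(X)}w^X$. Thus $F_G(w)=\Pf(W+K)$.

Let $N$ be obtained from $W+K$ by setting $w_v=0$ for $v\in S$. For $X\subseteq S$, the same expansion gives $T_{G,S}(w)_X=\pm\Pf N[[X]^c]$. The matrix $N$ is invertible for generic $w$, since $\Pf K=1$. The Pfaffian form of Jacobi's identity for complementary minors then gives
\[
T_{G,S}(w)_X=\pm\,\Pf N\cdot\Pf\bigl(N^{-1}[[X]]\bigr),
\]
with signs that do not depend on $w$. So the cone is parametrized by one scalar and the $s(2s-1)$ entries above the diagonal of $N^{-1}[[S]]$.
\end{proof}

We call $G'$ a \emph{$p$-perturbation} of $G$ if it is obtained from $G$ by at most $p$ operations, each of which complements the subgraph induced by some set of vertices. Up to a constant factor in $p$, this amounts to adding a symmetric matrix of rank at most $p$ to $A(G)$ and ignoring the diagonal.

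\begin{lemma}
\label{perturb}
If $G'$ is a $p$-perturbation of $G$, then $\dim(G,S)\leq2^p\dim(G',S)$.
\end{lemma}

\begin{proof}
It suffices to consider one complementation, on a set $B$. This multiplies the $X$ coordinate of the graph state by
\[
(-1)^{\binom{m}{2}}=\tfrac{1-i}{2}\,i^m+\tfrac{1+i}{2}\,(-i)^m,\qquad m=|X\cap B| .
\]
The factors $(\pm i)^m$ can be absorbed by rescaling the variables and the coordinates. Hence the cone for $G$ lies in the sum of two linear images of the cone for $G'$.
\end{proof}

Next we allow arbitrary pieces to be attached along cuts of small rank. Let $\mathcal P$ be a partition of $V(G)$. If $X\neq X'$ are parts, $Y\subseteq X$ and $Y'\subseteq X'$, then the parity of $e(Y,Y')$ depends only on $r(Y)$ and $r(Y')$. We denote it by $\langle r(Y),r(Y')\rangle$; this is a bilinear pairing of $R_X$ with $R_{X'}$.

\begin{definition}
A \emph{quotient} of $G$ by $\mathcal P$ is a graph with one vertex, called a \emph{marker} of $X$, for each part $X$ and each nonzero $r\in R_X$. Markers $r,r'$ of different parts are adjacent if and only if $\langle r,r'\rangle=1$. The adjacencies between markers of the same part may be chosen arbitrarily.
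\end{definition}

\begin{lemma}
\label{quotient}
Suppose every part of $\mathcal P$ has cut-rank at most $2$ and contains at most $k$ vertices of $S$. Let $Q$ be a quotient of $G$ by $\mathcal P$, and let $S'$ be the set of markers of the parts that meet $S$. Then $|S'|\leq3|S|$ and
\[
\dim(G,S)\leq\dim(Q,S')+2^{k+2}|S| .
\]
\end{lemma}

\begin{proof}
Each part has at most three markers, so $|S'|\leq3|S|$. Grouping the terms of $F_G$ gives
\begin{equation}
\label{grouped}
F_G(w)=\sum_{(r_X)}(-1)^{\sum_{\{X,X'\}}\langle r_X,r_{X'}\rangle}\prod_{X\in\mathcal P}a_X(r_X),
\end{equation}
where each $r_X$ ranges over $R_X$, and $a_X(r)$ is the sum of $(-1)^{e(Y)}w^Y$ over the sets $Y\subseteq X$ with $r(Y)=r$. By bilinearity, $F_Q$ is given by the same formula with $a_X$ replaced by $b_X$, where $b_X(r)$ is the corresponding sum over the sets of markers of $X$ that add up to $r$.

The vector $\lambda b_X\in\C^{R_X}$ depends on $\lambda$ and the variables of the markers of $X$. Where $\lambda=1$ and these variables are $0$, its Jacobian matrix is an identity matrix. Hence the vectors $\lambda b_X$ are dense in $\C^{R_X}$.

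In \eqref{grouped}, carry out the summation and the product over the parts that do not meet $S$. The result is a vector $\Theta$, indexed by the choices of $r_X$ for the parts that do meet $S$. Suppose first that $a_X$ is a multiple of a value of $b_X$ for every part $X$ disjoint from $S$. Then $\Theta$ is a projection of a point of the cone for $(Q,S')$: we retain the coordinates indexed by sets with at most one marker from each part. By density, $\Theta$ always lies in the closure of the projection of this cone.

Finally, $T_{G,S}(w)$ is a fixed polynomial function of $\Theta$ and of the coefficients of the $a_X(r)$, regarded as polynomials in the variables indexed by $X\cap S$, for the parts $X$ that meet $S$. This function is linear in $\Theta$. There are at most $|S|$ such parts, and each has at most $4\cdot2^k$ coefficients.
\end{proof}

\begin{theorem}
\label{local}
Let $k$ and $p$ be integers. Suppose that for every $G\in\cC$ and every well-linked set $S\subseteq V(G)$ with $|S|\geq k$, some $p$-perturbation of $G$ has a partition with these two properties.
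\begin{enumerate}
\item Every part has cut-rank at most $2$ and contains at most $k$ vertices of $S$.
\item Some quotient by the partition is a circle graph.
\end{enumerate}
Then $\cC$ is not universal, so parts (a) and (b) of Theorem~\ref{main} apply to $\cC$.
\end{theorem}

\begin{proof}
Choose $d\geq\max\{k,1\}$ so that $2^p(18d^2+2^{k+2}d)<2^d$. A free set $S$ of size $d$ would be well-linked, by Lemma~\ref{linked}. Lemmas~\ref{circle}, \ref{perturb} and~\ref{quotient} would then give $\dim(G,S)<2^d$, a contradiction.
\end{proof}

The hypothesis holds vacuously for a class of bounded rank-width, because its members have no large well-linked sets. By the grid theorem for vertex-minors~\cite{GKMW}, these include the classes that exclude a circle graph as a vertex-minor. The hypothesis also holds for the class of $p$-perturbations of circle graphs, using the partition into singletons. Observe that the perturbation and the partition need only exist. They may depend on $S$, and the algorithm never finds them.

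\begin{remark}
If $H$ is a vertex-minor of $G$, then $G$ produces the image of $\psi_H$ under a product of invertible single-qubit maps~\cite{VDD}. Taking $H=H_s$ and using condition 4 of Theorem~\ref{main}, we see that a class that is not universal must exclude some vertex-minor. Geelen's conjecture would follow from the converse.

Geelen, McCarty and Wollan have announced a structure theorem according to which a graph with an excluded vertex-minor decomposes into parts that are close to circle graphs (see~\cite{BGMMW}, and~\cite{M} for a local version). Theorem~\ref{local} is modeled on that description. We do not claim that the announced theorem implies its hypothesis.
\end{remark}

\section{Binary matroids}
\label{sec:matroid}

Let $M$ be a binary matroid on $E$, with cocycle space $\mathcal K$. Its multivariate weight enumerator is
\[
W_M(w)=\sum_{X\in\mathcal K}w^X .
\]
When $M$ is the cycle matroid of a graph, $W_M$ is the Ising partition function of that graph, up to normalization. For $X\subseteq S\subseteq E$, let $W_{M,S,X}$ be the sum of $w^{Y\setminus S}$ over the sets $Y\in\mathcal K$ with $Y\cap S=X$.

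\begin{corollary}
\label{matroid}
Let $\mathcal M$ be a class of binary matroids, and let $d\geq1$. Suppose that for every $M\in\mathcal M$ and every $d$-element set $S$, the $2^d$ polynomials $W_{M,S,X}$ satisfy some nonzero homogeneous polynomial equation. Then $W_M(w)$ can be computed in randomized polynomial time, given a binary representation of $M\in\mathcal M$ and $w\in\Q(i)^E$.
\end{corollary}

\begin{proof}
Bring the representation to the form $\begin{pmatrix}I&A\end{pmatrix}$. Let $G$ be the corresponding fundamental graph, the bipartite graph on $E$ with biadjacency matrix $A$. Apply $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ to each qubit of $\psi_G$ that corresponds to a column of $A$. The result is a nonzero multiple of the indicator vector of $\mathcal K$.

It follows that $W_M(w)$ is a known multiple of an amplitude of $G$. It also follows that the closure of the cone over the vectors $(W_{M,S,X}(w))_X$ is the image of the closure of the cone for $(G,S)$ under an invertible linear map. By hypothesis, then, $G$ has no free set of $d$ vertices. The corollary follows from Theorem~\ref{algorithm} and the formula for amplitudes in Section~\ref{sec:complete}.
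\end{proof}

The planar matroids are the binary matroids whose fundamental graphs are circle graphs~\cite{F}, or equivalently, those whose associated 3-matroids are regular~\cite{BT}. By Lemma~\ref{circle} they satisfy the hypothesis of Corollary~\ref{matroid}. The classical algorithms for the planar Ising model use particular Pfaffian identities. The corollary shows that any identities among boundedly many of the polynomials $W_{M,S,X}$, available for all sets $S$ of one fixed size, are enough for a polynomial-time algorithm.

\end{document}
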